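\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Maximal subanalytic modulations]{Maximal subanalytic modulations\\ of singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be an arbitrary globally subanalytic family of phases on $\R^n$, with real exponents allowed.
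We prove that a homogeneous singular integral, maximally modulated by $\Phi$, is bounded on $L^p(\R^n)$ for $1<p<\infty$ if and only if it satisfies a testing condition on the functions $e^{-i\psi}\one_B$, where $\psi\in\Phi$ and $B$ is a ball.
We also determine which such families, closed under scalar multiplication, can be used with every $L^2$ bounded Calder\'on--Zygmund operator.
The polynomial Carleson theorems of Lie and Zorin-Kranich are special cases.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Carleson and Hunt \cite{Car,Hun}, the Hilbert transform remains bounded on $L^p(\R)$ after maximal modulation by linear phases.
Sj\"olin \cite{Sjo} proved a multidimensional version, and Stein and Wainger \cite{SW} treated polynomial phases with no linear term.
General polynomials were handled by Lie \cite{Lie} on the line, and by Zorin-Kranich \cite{ZK} in all dimensions and for all H\"older continuous kernels.
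For convolution kernels, Fragkos and Krause \cite{FK} recently found another proof, which also gives discrete and variational estimates.

For other phases, several sufficient conditions are available.
Fractional powers combined with a linear term appear in \cite{GHLR,Ram}, and Blaschke products in \cite{Mna}.
The axiomatic theorem of Becker, van Doorn, Jamneshan, Srivastava, and Thiele \cite{BDJST} covers continuous phases whose mutual distance on a ball grows geometrically with the radius.
Rational phases have been studied at the level of scalar oscillatory integrals \cite{FW,ACP}.
Some condition is needed even for semialgebraic phases, since modulation by $\lambda\max(y-x,0)$ suppresses one half of the Hilbert kernel.
In this article we give a necessary and sufficient condition, for a class of phases that may have moving singularities, discontinuities, and a nontrivial homogeneous part of degree zero.

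We call a set or function \emph{tame} if it is definable in the structure $\R_{\mathrm{an}}^{\R}$ \cite{Mil}.
Thus tame sets are generated by Boolean operations, products, and projections from the graphs of polynomials, of analytic functions restricted to compact cubes, and of the powers $t^\alpha$, $t>0$, $\alpha\in\R$.
Semialgebraic and globally subanalytic sets are tame.
A \emph{tame family of phases} is a set $\Phi=\{\phi(\lambda,\cdot):\lambda\in\Lambda\}$, where $\phi:\Lambda\times\R^n\to\R$ is tame.

Fix $0<\tau\le1$.
A \emph{Calder\'on--Zygmund (CZ) kernel} satisfies $|K(x,y)|\lesssim|x-y|^{-n}$ and
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim\frac{|x-x'|^\tau}{|x-y|^{n+\tau}}
\quad\text{if }2|x-x'|<|x-y|.
\]
It is \emph{homogeneous} if $K(x,y)=\Omega(\frac{y-x}{|y-x|})|x-y|^{-n}$ for a $\tau$-H\"older function $\Omega$ on the unit sphere $S$.
We allow the available phases to depend on the point.
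Let $\Phi_x\subseteq\Phi$ be subfamilies such that $\{(x,\lambda):\phi(\lambda,\cdot)\in\Phi_x\}$ is a Borel set, and put
\begin{equation}\label{eq:T}
Tf(x):=\sup_{\phi\in\Phi_x}\ \sup_{0<r<R<\infty}\Big|\int_{r<|x-y|<R}K(x,y)e^{i\phi(y)}f(y)\,dy\Big|.
\end{equation}
Our analogue of the $T(1)$ condition of David and Journ\'e \cite{DJ} is
\begin{equation}\label{eq:test}
\sup_{\psi\in\Phi}\ \sup_{B\text{ ball}}\ \frac1{|B|}\int_B T(e^{-i\psi}\one_B)^p<\infty.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\Phi$ be a tame family and $K$ a homogeneous kernel.
The operator \eqref{eq:T} is bounded on $L^p(\R^n)$ for all $1<p<\infty$ if and only if \eqref{eq:test} holds for all $1<p<\infty$.
If $\Phi_x=\Phi$ for all $x$, these statements are also equivalent to \eqref{eq:test} with $p=1$.
\end{theorem}

\begin{theorem}\label{thm:all}
Let $\Phi$ be a tame family closed under multiplication by real numbers, and let $\Phi_x=\Phi$.
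The following are equivalent.
\begin{enumerate}
\item For every CZ kernel whose truncations are uniformly bounded on $L^2(\R^n)$, the operator \eqref{eq:T} is bounded on $L^p(\R^n)$ for all $1<p<\infty$.
\item Condition \eqref{eq:test} holds with $p=1$ for each homogeneous kernel in which $\Omega$ is a spherical harmonic of positive degree.
\end{enumerate}
\end{theorem}

No uniformity in the spherical harmonic is required.
We record one application of each theorem.

\begin{corollary}\label{cor:space}
Statement (1) of Theorem~\ref{thm:all} holds for every finite-dimensional vector space $\Phi$ of tame functions.
\end{corollary}

\begin{corollary}\label{cor:sym}
Let $G\subseteq O(n)$ be a compact group and $K$ a homogeneous kernel.
Let $\Phi_x$ consist of the phases $P(y)+Q(y-x)$, where $P$ is a real polynomial of degree at most $d$ and $Q$ is a $G$-invariant quotient of two such polynomials.
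Then \eqref{eq:T} is bounded on $L^p(\R^n)$ for all $d$ and all $1<p<\infty$ if and only if
\[
\int_G\big(\Omega(\gamma\theta)+\Omega(-\gamma\theta)\big)\,d\gamma=0\quad\text{for all }\theta\in S.
\]
\end{corollary}

These statements relate to earlier results as follows.
\begin{enumerate}
\item The main theorem of \cite{ZK} is Corollary~\ref{cor:space} for the space of polynomials of degree at most $d$.
We do not use that theorem in the proof.
\item Condition \eqref{eq:test} holds if the truncated integrals of $K(x,\cdot)e^{i(\phi-\psi)}$ are uniformly bounded for $\phi,\psi\in\Phi$, because the cutoff $\one_B$ only costs a logarithm of the relative distance to $\partial B$.
Thus scalar estimates of the kind proved in \cite{FW}, when known for differences of phases, imply maximal estimates.
\item Corollary~\ref{cor:sym} includes even kernels, to which the method of rotations does not apply.
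An example is the Beurling kernel, with $G$ generated by a rotation of order three.
\end{enumerate}

We borrow several ideas.
\begin{enumerate}
\item Scales are grouped according to the correlation of $f$ with the phase, and an exceptional set is removed for each selected phase.
This goes back to \cite{Car}, and our implementation is close to \cite{FK}.
\item Lemma~\ref{lem:tree} is a version of the tree estimates in \cite{Fef,ZK}.
\item The selection in Section~\ref{sec:select} starts with a matching pursuit \cite{MZ}.
\item Bernstein inequalities are deduced from bounded valency as in \cite{RY}.
The averaged Fourier decay used for a supremum over rough kernels is in the spirit of \cite{CDR}.
\end{enumerate}

There are three main new steps.
\begin{enumerate}
\item Around any point, a tame phase splits into a nonresonant part and boundedly many pieces of the form ``holomorphic phase plus homogeneous function of degree zero'' (Proposition~\ref{prop:structure}).
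\item A phase that correlates with $f$ can be continued, approximately and within $\Phi$, across most base points (Proposition~\ref{prop:select}).
This is why it suffices to test on members of $\Phi$.
\item A tree estimate holds for all the resulting angular factors simultaneously (Lemma~\ref{lem:rough}).
\end{enumerate}

Appendix~\ref{sec:counter} shows that Theorem~\ref{thm:main} fails for general $L^2$ bounded CZ kernels, and that it fails if logarithms are admitted in the phases.
We do not address whether closure under scalar multiplication can be omitted in Theorem~\ref{thm:all}.

\section{Tame functions}

\subsection{General notation}
The letters $C,c$ denote large and small positive constants, and $0<\delta\le1/2$.
We write $M$ for the Hardy--Littlewood maximal operator, $M_qf=(M|f|^q)^{1/q}$, and $r_B$ for the radius of a ball $B$.
A \emph{bump} on $B$ is a function supported in $\overline B$, bounded by $1$, with $\tau$-H\"older seminorm at most $r_B^{-\tau}$.
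Once a base point $x$ is fixed, we identify subsets of $S$ with cones with vertex $x$, and functions on $S$ with functions homogeneous of degree zero about $x$.
For $n=1$, a spherical cap means a point of $S=\{\pm1\}$.

Anything defined by a fixed first order formula from tame data and boundedly many real parameters belongs to a tame family.
Centers, radii, and tolerances will always be among these parameters.
Constants may depend on the family, but not on the parameters.
We use the following known facts.
\begin{enumerate}
\item[(T1)] Each set in a tame family is a union of $O(1)$ cells.
A cell is homeomorphic to $I\times(0,1)^m$, with $I$ a point or an interval, by a map preserving the first coordinate.
Tame functions are $C^1$ off a closed null set.
In one variable they are monotone and $C^1$ between $O(1)$ points \cite[Chapters 3, 4, 7]{vdD}.
\item[(T2)] A finite tame function of $\delta$ is at most $\delta^{-C}$ for small $\delta$ \cite{Mil}.
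\item[(T3)] A tame function agrees at each point with one of finitely many \emph{terms} \cite{Mil}.
These are compositions of polynomials, of powers $t^\alpha$ extended by zero to $t\le0$, and of functions analytic near $[-1,1]^m$ and set to zero outside that cube.
\item[(T4)] The domain of a tame function $g(\lambda,t)$, $t\in\R$, splits into finitely many tame sets, on each of which $g=a(\lambda)|t-\zeta(\lambda)|^\alpha U(\lambda,t)$ with $a,\zeta$ tame, $\alpha$ constant, and $1/2\le U\le2$ \cite{DS}.
\item[(T5)] A tame family of functions $S\to[0,1]$ has a $\delta$-net in $L^1(S)$ of cardinality at most $\delta^{-C}$.
Indeed, the subgraphs form a Vapnik--Chervonenkis class \cite[Chapter 5]{vdD}, to which the entropy bound of \cite{Dud} applies.
\end{enumerate}
In the lemmas below, all sets and functions range over tame families.

\begin{lemma}\label{lem:thick}
If $A\subseteq B(x,r)$, then $|\{y\in A:B(y,\delta r)\not\subseteq A\}|\lesssim\delta r^n$.
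The analogous statement holds for caps on $S$.
\end{lemma}
\begin{proof}
Put $A_0=A$ and $A_j=\{y:y+[-\delta r,\delta r]e_j\subseteq A_{j-1}\}$.
Each line meets $A_{j-1}$ in $O(1)$ intervals, so $|A_{j-1}\setminus A_j|\lesssim\delta r^n$.
If $y\in A_n$, then $B(y,\delta r)\subseteq A$.
On $S$, pass to cones.
\end{proof}

\subsection{Holomorphic extension}
\begin{lemma}\label{lem:bern}
Let $I\subset\R^n$ be a segment of length at most $r$, possibly a point, and let $g$ be holomorphic on the complex $\varrho$-neighborhood of $I$, where $\varrho\le r$.
If this neighborhood contains a real ball $B'$ of radius at least $\delta r$, then $|g|\le\delta^{-C}\sup_{B'}|g|$ on the complex $\frac34\varrho$-neighborhood of $I$.
\end{lemma}
\begin{proof}
Consider first a tame family of holomorphic functions on the unit ball of $\CC^n$.
By (T1), their nonconstant restrictions to complex lines are $N$-valent for a fixed $N$.
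Cartwright's theorem \cite[Chapter 2]{Hay} bounds an $N$-valent function on a smaller concentric disc by a constant times the largest of its first $N+1$ Taylor coefficients.
After normalizing $\max_{|\beta|\le N}|\partial^\beta g(0)|=1$, we therefore obtain a normal family, none of whose limits vanishes on a real ball.
Hence, for $0<a,b<1$,
\[
\sup_{z\in\CC^n,\,|z|\le a}|g(z)|\lesssim_{a,b}\sup_{y\in\R^n,\,|y|\le b}|g(y)|.
\]
Iterating along a chain of balls proves the lemma with a finite constant for each $\delta$.
The best constant is a monotone tame function of $\delta$, so (T2) applies.
\end{proof}

\begin{lemma}\label{lem:regular}
The members of $\Phi$ extend to a tame family of functions on $\CC^n$ with the following property.
Call $\phi$ \emph{regular} on a real ball if its extension is holomorphic on the complex ball with the same center and radius.
Then
\[
|\{y\in B(x,r):\phi\text{ is not regular on }B(y,\delta r)\}|\lesssim\delta r^n.
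\]
\end{lemma}
\begin{proof}
Extend each power holomorphically to $\{|\Im z|<\Re z\}$.
Extend each restricted analytic function to $\{\Re z\in[-1,1]^m,\ |\Im z|\le b\}$, with $b$ small.
Set these extensions to zero elsewhere.
This extends every term in a tame way.
Define $\phi(z)$ by the first term from (T3) that agrees with $\phi$ at $\Re z$.

By Lemma~\ref{lem:thick}, it suffices to show that each ball contains a ball of comparable radius on which $\phi$ is regular.
By the same lemma, we may assume that $\phi$ is a single term.
We argue by induction on terms.
Let $g$ be regular on $B$, and let $y_0$ maximize $|g|$ on the closure of $\frac12B$.
For any fixed $\eta>0$, Lemma~\ref{lem:bern} and the Cauchy estimates give $|g-g(y_0)|\le\eta|g(y_0)|$ on a complex ball about $y_0$ of radius comparable to $r_B$.
Since $g(y_0)$ is real, $g^\alpha$ is holomorphic on that ball.
For a restricted analytic function of $g_1,\dots,g_m$, apply this argument successively to all $g_j\pm1$.
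On the resulting complex ball, $(\Re g_j)_j$ either stays outside $[-1,1]^m$, or stays inside while $\Im g_j=O(\eta)$.
In both cases the composition is holomorphic.
\end{proof}

Given a base point $x$, write
\[
Eg(x+t\theta):=t\,\partial_t\,g(x+t\theta),\qquad \|g\|_r:=r\sup_{B(x,r)}|\nabla g|.
\]
Then $\|g\|_{r'}\le(r'/r)\|g\|_r$ for $r'\le r$.
If $g$ is regular on $B(x,4r)$ and $B'\subseteq B(x,4r)$ has radius $\delta r$, then
\begin{equation}\label{eq:UC}
\|g\|_{2r}\le\delta^{-C}\sup_{B'}|Eg|.
\end{equation}
To see this, apply Lemma~\ref{lem:bern} to $Eg=(z-x)\cdot\nabla g$.
Since $Eg(x)=0$, the Schwarz lemma and radial integration bound $g-g(x)$ on the complex ball of radius $3r$.
The Cauchy estimates now give \eqref{eq:UC}.

\subsection{Behavior along rays}
In this subsection the base point is the origin.

\begin{lemma}\label{lem:radii}
Let $A\subset\R^n\setminus\{0\}$ meet each ray in a finite set.
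There are $O(1)$ radii such that, for every $\delta$ and outside a set of directions of measure $O(\delta)$, the modulus of each point of $A$ is within a factor $\delta^{-C}$ of one of these radii.
\end{lemma}
\begin{proof}
By (T1), we may assume $A=\{r(\theta)\theta:\theta\in S\}$ with $r>0$.
Extend $r$ homogeneously.
By (T4), on each line $r$ varies by a bounded factor on every interval of length $2\delta$ whose center is $2\delta$-separated from a set of $O(1)$ points.
Add this requirement of bounded ratio to the definition of $A_j$ in the proof of Lemma~\ref{lem:thick}.
It follows that, for $\theta$ outside a set of measure $O(\delta)$, the function $r$ varies by at most a fixed factor $C_0$ on the cap of radius $2\delta$ about $\theta$.

Let $m(t)\in[0,1]$ be the supremum of the radii of caps on which $t/C_0\le r\le C_0t$.
Then $m(r(\theta))>\delta$ for the above $\theta$.
Only $O_\delta(1)$ disjoint $\delta$-caps fit into $S$, so the ratio of the endpoints of a component of $\{m>\delta\}$ is $O_\delta(1)$.
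By (T2), this ratio is at most $\delta^{-C}$.
The closure of each such component contains an endpoint of one of the $O(1)$ monotonicity intervals of $m$.
These endpoints are the required radii.
\end{proof}

\begin{lemma}\label{lem:profile}
For $g:\R^n\to\R$ there are $O(1)$ radii such that the following holds on every interval $(a,b)$, $0<a<b<\infty$, containing none of them.
Put
\[
h(\theta)=g(\sqrt{ab}\,\theta),\qquad \Gamma=\{\theta\in S:|Eg(\sqrt{ab}\,\theta)|\le1\}.
\]
For each $0<\eta<1$ and all $\theta$ outside a set of measure $O(\eta^c)$, the function $t\mapsto g(t\theta)$ is $C^1$ on $[a/\eta,\eta b]$, and on this interval
\[
|g(t\theta)-h(\theta)|+|Eg(t\theta)|\lesssim\eta^c\ \text{ if }\theta\in\Gamma,
\qquad |Eg(t\theta)|\gtrsim\eta^{-c}\ \text{ if }\theta\notin\Gamma.
\]
\end{lemma}
\begin{proof}
Apply (T4) to $Eg$, and cut also at $t=|\zeta|/2$ and $t=2|\zeta|$.
Together with (T1), this divides each ray, in a tame way, into $O(1)$ intervals with the following properties.
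The function $g$ is $C^1$, the sign of $|Eg|-1$ is constant, and either the ratio of the endpoints is bounded or $|Eg|\sim\kappa t^\alpha$.
Here $\kappa\ge0$ and $\alpha$ belongs to a fixed finite set.

If $\alpha=0$ and $\kappa>0$ on $[t_0,t_1]$, then $|g(t\theta)-g(t_0\theta)|\sim\kappa\log(t/t_0)$.
By (T4) for this difference, $[2t_0,t_1]$ splits into $O(1)$ intervals that have bounded ratio or on which $\log(t/t_0)$ is comparable to a multiple of a power of $t$.
On each of them the logarithm varies by a bounded factor, so $t_1/t_0\lesssim1$.
Thus on long intervals either $Eg=0$ or $\alpha\ne0$.

We may assume that $\eta$ is small and $a/\eta\le\eta b$.
Apply Lemma~\ref{lem:radii} to the cut points.
Outside a set of directions of measure $O(\eta^c)$, none of them lies in $(a\eta^{-1/2},b\eta^{1/2})$.
The power law gives the bounds on $Eg$, and integration gives the bound on $g-h$.
\end{proof}

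We call $\omega:=e^{ih}\one_\Gamma$ the \emph{profile} of $g$ on $(a,b)$, and put $\eta(r):=\max(a/r,r/b)$.
Let $A_r=\{r/4\le|y|\le r\}$, and let $w$ be a bump on $B(0,r)$ supported in $A_r$.
Lemmas~\ref{lem:profile} and~\ref{lem:vdc} give
\begin{equation}\label{eq:profile}
\int_{A_r}|e^{ig}\one_\Gamma-\omega|+\Big|\int(e^{ig}-\omega)w\Big|\lesssim\eta(r)^cr^n.
\end{equation}

\section{Decomposition of a phase}

Fix $\phi\in\Phi$ and a base point $x$.

\begin{definition}
Let $0<\delta\le1/4$ and $y\ne x$.
The phase $\phi$ \emph{$\delta$-resonates with $\psi\in\Phi$ at $y$} if $\psi$ is regular on $B(x,10|y-x|)$, $\phi$ is regular on the \emph{resonance ball} $B(y,\delta|y-x|)$, and $|\nabla(\phi-\psi)|\le(\delta|y-x|)^{-1}$ on the resonance ball.
\end{definition}

This condition becomes weaker as $\delta$ decreases.
The next lemma provides one bounded list of phases that accounts for all resonances, at all scales and for all $\delta$.
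For the rest of this section we take $x$ as the origin.

\begin{lemma}\label{lem:list}
For each $R>0$ there are $O(1)$ pairs $(\psi_j,t_j)$, with $\psi_j\in\Phi$ regular on $B(0,10t_j)$, such that the following holds.
If $\phi$ $\delta$-resonates with $\psi$ at $y$ and $|y|\le R$, then for some $j$ we have $t_j\ge\delta^C|y|$ and $\|\psi-\psi_j\|_{\delta^C|y|}\le1$.
\end{lemma}
\begin{proof}
Let $Y$ be the set of points $y$ with $|y|\le R$ at which a resonance occurs.
For $y\in Y$, let $\rho(y)$ be half the supremum of the possible $\delta$, and choose $\psi_y$ with which $\phi$ $\rho(y)$-resonates at $y$.
Put $t(y)=\rho(y)^N|y|$, where $N$ is a large constant.
Decompose the tame set $\{(t(y),y):y\in Y\}$ into $O(1)$ cells.
In each cell choose a point $y_j$ at which $t(\cdot)$ is at least half its supremum, and put $\psi_j=\psi_{y_j}$ and $t_j=|y_j|$.

Fix $y\in Y$ and write $t=t(y)/2$.
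By (T1), there is a connected set $P\subseteq\{z\in Y:t(z)\ge t\}$ containing $y$ and some $y_j$.
For $m\ge0$, put $\delta_m=2^{-m/N}/4$ and cover $\{2^mt\le|z|\le2^{m+1}t\}$ by $O(\delta_m^{-n})$ open balls of radius $\delta_m2^mt/100$.
If $z,z'\in P$ lie in one such ball, then $\rho(z),\rho(z')\ge\delta_m$, and the ball is contained in both resonance balls.
By \eqref{eq:UC},
\[
\|\psi_z-\psi_{z'}\|_t\le2^{-m}\|\psi_z-\psi_{z'}\|_{2^mt}\le2^{-m}\delta_m^{-C},
\]
with $C$ independent of $N$.
Since $P$ is connected, $y$ and $y_j$ are joined by a chain of distinct balls in which consecutive balls share a point of $P$.
For $N>2(C+n)$ we obtain
\[
\|\psi_y-\psi_j\|_t\lesssim\sum_{m\ge0}2^{-m}\delta_m^{-C-n}\lesssim1.
\]
Finally, if $\phi$ $\delta$-resonates with $\psi$ at $y$, then $t_j\ge t\gtrsim\delta^N|y|$, and $\|\psi-\psi_y\|_{|y|}\le\delta^{-C}$ by \eqref{eq:UC}.
Decreasing the radius by a power of $\delta$ completes the proof.
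\end{proof}

\begin{proposition}\label{prop:structure}
Every interval $(R_-,R_+)$ with $0<R_-<R_+<\infty$ is divided by $O(1)$ points into \emph{gaps} $(a,b)$ with the following properties.
For each gap there are $\psi_1,\dots,\psi_m\in\Phi$, $0\le m\lesssim1$, regular on $B(0,10b)$, such that Lemma~\ref{lem:profile} holds on $(a,b)$ for each $\phi-\psi_j$.
Denote the profiles by $\omega_j=e^{ih_j}\one_{\Gamma_j}$, and put $\Gamma_0=S\setminus\bigcup_{j\ge1}\Gamma_j$.
\begin{enumerate}
\item We have $|\Gamma_j\cap\Gamma_{j'}|\lesssim(a/b)^c$ for $j\ne j'$.
\item Suppose that $\phi$ $\delta$-resonates with $\psi$ at $y$, that the resonance ball lies in the cone $\Gamma_j$, and that $\eta(|y|)\le\delta^{C}$.
Then $j\ne0$ and $\|\psi-\psi_j\|_{2|y|}\le\delta^{-C}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:list} with $R=R_+$.
Cut at the radii $t_j$, at the radii given by Lemma~\ref{lem:profile} for $\phi-\psi_j$, and at the radii $\sup\{r\le\min(t_j,t_{j'}):\|\psi_j-\psi_{j'}\|_r\le1\}$.
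For a given gap, retain the phases with $t_j\ge b$.
Call two of them \emph{close} if $\|\psi_j-\psi_{j'}\|_b\le1$.
Otherwise we have $\|\psi_j-\psi_{j'}\|_a\ge1$.
Let $\psi_1,\dots,\psi_m$ be a maximal subcollection in which no two phases are close.

For (1), put $r=\sqrt{ab}$ and $\delta=|\Gamma_j\cap\Gamma_{j'}|$, and suppose that $\delta$ is much larger than $(a/b)^c$.
By Lemmas~\ref{lem:profile} and~\ref{lem:thick}, $|E(\psi_j-\psi_{j'})|\lesssim1$ on a ball in $A_r$ of radius $\gtrsim\delta r$.
Thus $(b/a)^{1/2}\le\|\psi_j-\psi_{j'}\|_r\lesssim\delta^{-C}$ by \eqref{eq:UC}, which gives (1) with a smaller $c$.

For (2), suppose first that $j\ne0$.
By Lemma~\ref{lem:profile}, $|E(\phi-\psi_j)|\lesssim1$ on at least half of the resonance ball.
Hence $|E(\psi-\psi_j)|\lesssim1/\delta$ on a ball of comparable radius, and \eqref{eq:UC} applies.

Suppose now that $j=0$.
The radius supplied by Lemma~\ref{lem:list} exceeds $a$, so it is at least $b$.
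The corresponding phase is close to some $\psi_l$ with $1\le l\le m$.
By \eqref{eq:UC}, $\|\psi-\psi_l\|_{2|y|}\le\delta^{-C}$.
Thus $|E(\phi-\psi_l)|\le\delta^{-C}$ on the resonance ball, which is disjoint from $\Gamma_l$.
This contradicts Lemma~\ref{lem:profile} when $\eta(|y|)$ is less than a sufficiently high power of $\delta$.
\end{proof}

Fix a tame family $\calZ$ of cones that contains $\R^n$ and all the cones $\Gamma_j$, $j\ge0$, for all $\phi$, $x$, and gaps.

\section{Selection algorithm}\label{sec:select}

Choose a smooth $\chi$ supported in $[1/4,1]$ with $\sum_s\chi(2^{-s}t)=1$ for $t>0$, and put
\[
T_sF(x):=\int K(x,y)\chi(2^{-s}|x-y|)F(y)\,dy.
\]
Sharp truncations and sums of $T_sF$ over intervals of integers differ by $O(MF)$.
We may therefore work with such sums.
We restrict them to $s_{\min}\le s\le s_{\max}$, and all estimates will be independent of these two bounds.
Define
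\[
\size(F,x,s):=\sup\Big\{2^{-sn}\Big|\int Fw\Big|:w\text{ is a bump on }B(x,2^s)\Big\},
\]
so that $|T_sF(x)|\lesssim\size(F,x,s)\lesssim MF(x)$.
Fix $1<q<\infty$ and $f\in L^q(\R^n)$.
Let $k_0$ be a large constant and $\eps_k=2^{-k}$.
A \emph{top} is a pair $(\psi,D)$, where $D$ is a ball with $100r_D\le2^{s_{\max}}$ and $\psi\in\Phi$ is regular on $100D$.

\begin{proposition}\label{prop:select}
For $k>k_0$ there are countable collections of tops $\calR_k\subseteq\calR_{k+1}$ and sets $X_k$ with
\[
\sum_{(\psi,D)\in\calR_k}|D|\le\eps_k^{-C}\|f\|_q^q,\qquad|X_k|\le\eps_k\|f\|_q^q,
\]
such that the following holds with $\delta=\eps_k^C$.
Let $x\notin X_k$, $M_qf(x)\le1$, and $\phi\in\Phi$.
There is a set of $O(k)$ \emph{exceptional scales}, containing no $s$ for which $\phi$ is regular on $B(x,2^{s+1})$, with this property.
If $s\le s_{\max}$ is not exceptional, $Z\in\calZ$ has vertex $x$, and
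\[
\size(fe^{i\phi}\one_Z,x,s)\ge\eps_k,
\]
then there are $(\psi,D)\in\calR_k$ with $x\in D$ and a point $y$ with $\delta2^s\le|y-x|\le\min(2^s,r_D)$ such that $\phi$ $\delta$-resonates with $\psi$ at $y$ and the resonance ball lies in $Z$.
\end{proposition}
\begin{proof}
Write $\eps=\eps_k$.
We use parameters $\eps\gg\delta_1\gg\dots\gg\delta_7=\delta$, each a sufficiently high fixed power of the preceding one.
Nestedness of the $\calR_k$ is obtained at the end by taking unions.

\emph{Step 1: atoms.}
Let $f_k$ be the restriction of $f$ to $\{\eps^2\le|f|\le\eps^{-2/(q-1)}\}$.
Then $\|f_k\|_2^2\le\eps^{-C}\|f\|_q^q$, and $M(f-f_k)(x)\lesssim\eps^2$ whenever $M_qf(x)\le1$.
An \emph{atom} of scale $s$ is a function $v=we^{-i\phi'}\one_{Z'}$, where $\phi'\in\Phi$, $Z'\in\calZ$, and $w$ is a bump on a ball $B'$ of radius $2^s$.

Start with the remainder $u=f_k$, and go through $s=s_{\max},s_{\max}-1,\dots$.
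As long as some atom of scale $s$ satisfies $|\langle u,v\rangle|\ge\eps2^{sn}/2$, select it and replace $u$ by $u-c\eps\zeta v$, where $\zeta=\langle u,v\rangle/|\langle u,v\rangle|$.
Each step decreases $\|u\|_2^2$ by $\gtrsim\eps^2|B'|$.
Thus each scale is completed after finitely many steps, and the selected atoms satisfy
\begin{equation}\label{eq:pack}
\sum|B'|\le\eps^{-C}\|f\|_q^q.
\end{equation}
Put into $X_k$ the points that lie in more than $1/\delta_1$ of the balls $2B'$.

\emph{Step 2: tops.}
Fix a selected atom, with phase $\phi'$ and ball $B'$ of radius $\ell$.
Put into $X_k$ the points $z\in2B'$ for which $\phi'$ is not regular on $B(z,\delta_3\ell)$.
Cover the rest of $2B'$ by $O(\delta_3^{-n})$ balls $D$ of radius $\delta_3\ell/100$ centered in that set, and put the pairs $(\phi',D)$ into $\calR_k$.

Next, for each grid point $y\in3B'\cap\delta_4\ell\Z^n$, let $W_y$ be the set of $z\in B(y,2\ell)$ that have a \emph{witness} $\psi\in\Phi$ in the following sense:
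\[
\psi\text{ is regular on }B(z',\delta_6\ell)\text{ for all }z'\in[y,z],
\qquad|\nabla(\psi-\phi')|\le(\delta_4\ell)^{-1}\text{ on }B(y,\delta_6\ell).
\]
This set is tame and star-shaped about $y$.
Hence its dilate $W_y^+$ about $y$ by the factor $(1-\delta_5)^{-1}$ satisfies $|W_y^+\setminus W_y|\lesssim\delta_5\ell^n$.
Put $W_y^+\setminus W_y$ into $X_k$.
Cover $W_y$ by $O(\delta_6^{-n})$ balls $D$ of radius $\delta_6\ell/100$ centered in $W_y$.
Pair each ball with a witness for its center, and put these pairs into $\calR_k$.
The required measure bounds follow from \eqref{eq:pack} and Lemma~\ref{lem:regular}.

\emph{Step 3: correlation with an atom.}
Let $x,\phi,Z,s$ be as in the statement, and put $r=2^s$.
The remainder after scale $s$ contributes at most $\eps/2$ to the size, and $f-f_k$ contributes $O(\eps^2)$.
Thus $|\int ve^{i\phi}\one_Zw|\gtrsim\delta_1r^n$ for some bump $w$ on $B(x,r)$ and some selected atom $v$ with $\ell\ge r$ and $x\in2B'$.
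By Lemma~\ref{lem:vdc}, the tame set
\[
H=\{y\in Z\cap B(x,r):|\nabla(\phi-\phi')(y)|\le(\delta_2r)^{-1}\}
\]
has measure at least $\delta_2r^n$.

Let $A=\{y\ne x:\phi\text{ is regular on }B(y,\delta_3|y-x|)\}$.
Apply Lemma~\ref{lem:radii} to the boundary points of $A$ along the rays from $x$.
Declare $s$ exceptional if $2^s$ is within a factor $1/\delta_7$ of one of the resulting radii and $\phi$ is not regular on $B(x,2^{s+1})$.
For any other $s$, Lemmas~\ref{lem:regular} and~\ref{lem:radii} show that the tame set
\[
A'=\{y:|y-x|\ge\delta_3r,\ \ x+t(y-x)\in A\text{ for }\delta_6^2\le t\le1\}
\]
covers $B(x,r)$ up to measure $O(\delta_3r^n)$.
By Lemma~\ref{lem:thick}, $H\cap A'$ contains a ball of radius $2\delta_3r$.

\emph{Step 4: continuation to $x$.}
If $r\le\delta_3\ell/100$, let $y$ be the center of this ball, and take a top $(\psi,D)=(\phi',D)$ of the first kind with $x\in D$.

Otherwise, choose a grid point $y$ with $B(y,\delta_3r)\subseteq H\cap A'$.
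Then $\phi$ is a witness for $x+\delta_5(y-x)$, so $x\in W_y^+$.
Since $x\notin X_k$, it follows that $x\in W_y$.
Take a top $(\psi,D)$ associated with $W_y$ such that $x\in D$.

In both cases $r_D\ge\delta_6r/100$, the phase $\psi$ is regular on $B(z,\delta_6r/2)$ for all $z\in[x,y]$, and $|\nabla(\phi-\psi)|\le2/(\delta_4r)$ on $B(y,\delta_6r)$.
Put $y_1=x+\delta_6^2(y-x)$ and $\varrho=\delta_3|y_1-x|$.
Both phases are holomorphic on the complex $\varrho$-neighborhood of $[y_1,y]$.
Lemma~\ref{lem:bern}, applied to the partial derivatives, gives $|\nabla(\phi-\psi)|\le(\delta_7r)^{-1}$ on $B(y_1,\varrho/2)$.
Thus $\phi$ $\delta_7$-resonates with $\psi$ at $y_1$.
The resonance ball lies in $Z$, since $Z$ is a cone containing $B(y,\delta_3r)$.
\end{proof}

\section{Estimates for trees}

Fix a ball $D$, a function $F\in L^q$, and a small $\eps>0$.
A scale $s\ge s_{\min}$ with $2^s\le r_D$ is \emph{admissible} at $x\in D$ if $M_qF(x)\le1$ and
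\[
\size(F,x,s')\le\eps\quad\text{whenever }2^s\le2^{s'}\le20r_D.
\]
The admissible pairs $(x,s)$ play the role of a tree, and we may assume that there is at least one.
For a function $v$, write $v_s=2^{-sn}v(2^{-s}\cdot)$.
Let $\mathcal S$ be the set of functions of integral zero, supported in $B(0,2)$, with $C^{n+2}$ norm at most $1$.
We use standard CZ theory, including Cotlar's inequality and vector-valued estimates \cite[Chapters I, II]{Ste}.

\subsection{Smooth kernels}
\begin{lemma}\label{lem:tree}
Let $A<\infty$.
Outside a set of measure $O_A(\eps^A|D|)$, we have $|\sum_{s\in\sigma}v_s*F(x)|\lesssim\eps^{1/2}$ for all $v\in\mathcal S$ and all intervals $\sigma$ of scales admissible at $x$.
If the truncations of $K$ are uniformly bounded on $L^2$, the same holds for $\sum_{s\in\sigma}T_sF(x)$.
\end{lemma}
\begin{proof}
The function $d(y)=\inf\{2^s+|x-y|:s\text{ is admissible at }x\}$ is positive and $1$-Lipschitz.
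Take a Whitney partition of unity $(\chi_L)$ on boundedly overlapping balls $L=B(y_L,\ell_L)$, $\ell_L=d(y_L)/10$, with $\chi_L\ge0$, $|\nabla\chi_L|\lesssim1/\ell_L$, and $\int\chi_L\sim|L|$.
Keep only the balls that meet $4D$.
Each lies in a ball $B(x,2^{s'})$ of comparable radius on which the admissibility bounds hold.
Hence $\int_L|F|\lesssim|L|$, and $|\int Fw|\lesssim\eps|L|$ for bumps $w$ on $L$.

Put $c_L=\int F\chi_L/\int\chi_L$ and $G=\sum_Lc_L\chi_L$, so that $|G|\lesssim\eps\one_{6D}$.
Let $w$ be a bump on $B(y,\rho)\subseteq4D$ with $\rho\ge d(y)/10$.
The balls $L$ that meet $B(y,\rho)$ have $\ell_L\lesssim\rho$.
Since $(F-c_L)\chi_L$ has integral zero, we may subtract $w(y_L)$ from $w$ on each $L$.
This gives
\begin{equation}\label{eq:whitney}
\rho^{-n}\Big|\int(F-G)w\Big|\lesssim\eps\sum_{L\cap B(y,\rho)\ne\emptyset}(\ell_L/\rho)^{n+\tau}.
\end{equation}
The sum of the right-hand side over a dyadic sequence of such $\rho$ is $\lesssim\eps\sum_L(M\one_L(y))^{1+\tau/n}$.
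By the Fefferman--Stein inequality, this has $L^u$ norm $O_u(\eps|D|^{1/u})$ for $1<u<\infty$.
The maximal truncations applied to $G$ obey the same bound.
Chebyshev's inequality with large $u$ proves the claim for $T_s$.

The same argument applies to dilates of a fixed Lipschitz function of integral zero supported in $B(0,3)$, with a bound linear in the Lipschitz constant.
By Fourier expansion, each $v\in\mathcal S$ equals $\sum_{\nu\in\Z^n}b_\nu(e^{i\nu\cdot z}-c_\nu)\zeta(z)$.
Here $|b_\nu|\lesssim(1+|\nu|)^{-n-2}$, the cutoff $\zeta\ge0$ is fixed, and $c_\nu$ makes the integral vanish.
Summing the $L^u$ bounds over $\nu$ treats all $v$ at once.
\end{proof}

\subsection{Kernels with a profile}
Let $K$ be homogeneous.
Let $\omega$ range over the profiles of the differences $\phi-\psi$, with $\phi,\psi\in\Phi$ and arbitrary base points.
Write $m(\omega)$ for the mean of $\Omega\omega$ on $S$, and put
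\[
\kappa^\omega(z):=\chi(|z|)|z|^{-n}\big((\Omega\omega)(-z/|z|)-m(\omega)\big).
\]

\begin{lemma}\label{lem:rough}
Let $A<\infty$.
Outside a set of measure $O_A(\eps^A|D|)$, for all profiles $\omega$ and all intervals $\sigma$ of scales admissible at $x$,
\[
\Big|\sum_{s\in\sigma}\kappa_s^\omega*F(x)\Big|\lesssim\eps^c+\eps^{-1/2}\max_{s\in\sigma}|\kappa_s^\omega*F(x)|.
\]
\end{lemma}
\begin{proof}
We may assume that $F$ vanishes outside $30D$, so $\|F\|_q^q\lesssim|D|$.
In this proof all scales satisfy $2^{s_{\min}}\le2^s\le r_D$.
Choose a real radial $\Delta\in C_c^\infty(B(0,1))$ of integral zero with $\int_0^\infty\widehat\Delta(t\xi)^2\,dt/t=1$ for $\xi\ne0$.
Put $\Delta^t=t^{-n}\Delta(\cdot/t)$.
The functions $P^t=\int_t^\infty\Delta^{t'}*\Delta^{t'}\,dt'/t'$ form a smooth approximate identity supported in $\{|z|\le2t\}$.
Vector-valued CZ theory gives, uniformly in $t$,
\begin{equation}\label{eq:LP}
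\Big\|\sup_\sigma\Big|\sum_{s\in\sigma}\Delta^t_s*H_s\Big|\Big\|_u\lesssim_u\Big\|\Big(\sum_s|H_s|^2\Big)^{1/2}\Big\|_u,\qquad1<u<\infty.
\end{equation}
Let $\gamma=1/(4n+8)$, $t_0=\eps^\gamma$, and $t_1=\eps^{C_A}$ with $C_A$ large.

\emph{Step 1: a finite set of kernels.}
We claim that there is a set $\mathcal N$ of $\eps^{-O_A(1)}$ uniformly bounded functions, of integral zero and supported in the unit ball, such that each $\kappa=\kappa^\omega$ satisfies $(\kappa-\kappa')*P^{t_1}\in\mathcal S$ for some $\kappa'\in\mathcal N$.

Write $\omega=e^{ih}\one_\Gamma$, and let $N$ be a high power of $1/t_1$.
Let $\Gamma'$ consist of the centers of the $1/N$-caps in $\Gamma$ on which $|\nabla h|\le N$.
By Lemmas~\ref{lem:vdc} and~\ref{lem:thick}, replacing $\Gamma$ by $\Gamma'$ changes the integrals of $\kappa$ against functions of unit $C^1$ norm by $O(N^{-\tau/2})$.
The tame set $h(\Gamma')$ is covered by $O(N^{n-1})$ unit intervals.
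It therefore consists of $O(1)$ intervals of length $O(N^{n-1})$.
On the preimage of each, write $h=b+CN^{n-1}h'$ with $b$ constant and $1/2\le h'\le1$, and extend $h'$ by zero.
Approximate $e^{ib}$ within $1/N$, and approximate $h'$ within $N^{-n}$ in $L^1(S)$ using (T5).
This approximates $e^{ih}\one_{\Gamma'}$ within $O(1/N)$ in $L^1(S)$ by one of $N^{O(1)}$ functions, which proves the claim.

We now split
\begin{equation}\label{eq:split}
\kappa=(\kappa-\kappa')*P^{t_1}+\kappa'*P^{t_0}+\int_0^{t_1}\Delta^t*\kappa*\Delta^t\,\frac{dt}t+\int_{t_1}^{t_0}\Delta^t*\kappa'*\Delta^t\,\frac{dt}t.
\end{equation}
The sum of the first two terms belongs to $O(\eps^{-1/4})\mathcal S$.
By Lemma~\ref{lem:tree}, it contributes $O(\eps^{1/4})$ to each admissible sum, off an acceptable set.

\emph{Step 2: high frequencies.}
Let $\pi^\theta$ be the image of the measure $\chi(\rho)\,d\rho/\rho$ under $\rho\mapsto\rho\theta$.
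Each $\kappa$ is an integral of the $\pi^\theta$ against a bounded function on $S$.
Consider
\[
\Big(\sum_s|\pi_s^\theta*\Delta_s^t*F(x)|^2\Big)^{1/2}.
\]
Its norm in $L^u(\R^n\times S)$ is $O_u(\|F\|_u)$ for $1<u<\infty$, by the one-dimensional Fefferman--Stein inequality and Littlewood--Paley theory.
For $u=2$ it is $O(t^{1/2}\|F\|_2)$, since $\int_S|\widehat{\pi^\theta}(\xi)|^2\,d\theta\lesssim(1+|\xi|)^{-1}$.
Interpolate and use \eqref{eq:LP}.
The supremum over $\omega$ and $\sigma$ of the contribution of the third term in \eqref{eq:split} then has $L^q$ norm $O(t_1^c|D|^{1/q})$.
For large $C_A$, it is at most $\eps$ off an acceptable set.

\emph{Step 3: the interior of the tree.}
Fix $\kappa'\in\mathcal N$.
For $t_1\le t\le t_0$, put
\[
U_s^t=\one_{3D\cap\{d\le10\cdot2^st\}}\,\Delta_s^t*F,\qquad
V_s^t=\kappa'_s*\big(\one_{3D\cap\{10\cdot2^st<d\le4\cdot2^s\}}\,\Delta_s^t*F\big).
\]
If $s$ is admissible at $x$, then $d\le3\cdot2^s$ on $B(x,2^{s+1})$.
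The last term of \eqref{eq:split} therefore contributes
\[
\int_{t_1}^{t_0}\Delta_s^t*\kappa_s'*U_s^t(x)\,\frac{dt}t+Y_s(x),\qquad Y_s:=\int_{t_1}^{t_0}\Delta_s^t*V_s^t\,\frac{dt}t.
\]
By \eqref{eq:whitney} and the Littlewood--Paley inequality for $G$, the square function of $(U_s^t)_s$ has $L^u$ norm $O_u(\eps|D|^{1/u})$.
Apply the Fefferman--Stein inequality and \eqref{eq:LP}, and take $u$ large enough to absorb the cardinality of $\mathcal N$.
Off an acceptable set, all interval sums of the first integral are at most $\eps^{1/2}$, for all $\kappa'$.
We have shown that
\begin{equation}\label{eq:rest}
\Big|\sum_{s\in\sigma}(\kappa_s*F-Y_s)(x)\Big|\lesssim\eps^{1/4}
\end{equation}
for all admissible intervals $\sigma$, including singletons.

\emph{Step 4: the boundary of the tree.}
Let $F^{(s)}=|F|\one_{4D\cap\{2^st_1<d\le5\cdot2^s\}}$, and put
\[
\nu_s(x)=2^{-sn}\int_{B(x,2\cdot2^s)}F^{(s)},\qquad\mu_s(x)=2^{-sn}\int_{B(x,3\cdot2^s)}F^{(s)},\qquad\mu=\sum_s\mu_s.
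\]
Then $|V_s^t(z)|\lesssim\nu_s(z)\le\mu_s(x)$ for $|z-x|\le2^s$.
At each point only $O_A(\log(1/\eps))$ of the $F^{(s)}$ are nonzero.
Thus, for $g\ge0$,
\[
\int\mu g\lesssim_A\log(1/\eps)\sum_L\Big(\int_L|F|\Big)\inf_LMg\lesssim\log(1/\eps)\int_{6D}Mg.
\]
By duality, $\|\mu\|_u\lesssim_{A,u}\log(1/\eps)|D|^{1/u}$.
We may therefore assume $\mu(x)\le\eps^{-\gamma/4}$.

Put $\beta_s=\min(1,2^{-s}\dist(\cdot,\{\nu_s>\eps^\gamma\}))$.
Then
\[
\sum_s|\beta_sV_s^t|^2\lesssim\eps^\gamma\mu,\qquad
|\beta_s\,(\Delta_s^t*V_s^t)-\Delta_s^t*(\beta_sV_s^t)|\lesssim t\mu_s.
\]
Using \eqref{eq:LP} with large $u$ once more, we obtain $|\sum_{s\in\sigma}\beta_sY_s(x)|\lesssim\eps^{\gamma/4}$ for all $\sigma$ and $\kappa'$, off an acceptable set.
If $\beta_s(x)<1$, then $\mu_s(x)>\eps^\gamma$, and this happens for at most $\eps^{-5\gamma/4}$ scales.
At those of them that lie in $\sigma$, we have $|Y_s(x)|\lesssim|\kappa_s*F(x)|+\eps^{1/4}$ by \eqref{eq:rest}.
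Since $\gamma\le1/12$, these bounds and \eqref{eq:rest} prove the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Necessity of \eqref{eq:test} is immediate.
For sufficiency, we show that $Tf\lesssim1$ outside a set of measure $O(\|f\|_q^q)$.
By homogeneity, $T$ then has weak type $(q,q)$ for every $1<q<\infty$, and interpolation completes the proof.

\subsection{Reduction to trees}\label{sec:reduce}
This subsection applies to any CZ kernel.
Remove the sets $X_k$ and $\{M_qf>c\eps_{k_0}\}$.
At a remaining point $x$, every function dominated by $|f|$ has size less than $\eps_{k_0}$ at all scales.

Fix such an $x$, a phase $\phi\in\Phi_x$, and an interval of scales in $[s_{\min},s_{\max}]$.
Apply Proposition~\ref{prop:structure} to the corresponding range of radii.
All but $O(1)$ scales satisfy $[2^{s-2},2^s]\subset(a,b)$ for some gap.
Fix a gap, and let $\sigma$ be the interval of these scales.
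Since $\sum_{s\in\sigma}\eta(2^s)^c\lesssim1$, part (1) of that proposition, \eqref{eq:profile}, and H\"older's inequality give
\[
\sum_{s\in\sigma}T_s(fe^{i\phi})(x)=\sum_{s\in\sigma}T_s(fe^{i\phi}\one_{\Gamma_0})(x)+\sum_{j=1}^m\sum_{s\in\sigma}T_s(f\omega_je^{i\psi_j})(x)+O(1).
\]
For $k>k_0$, let $N_k$ consist of the exceptional scales from Proposition~\ref{prop:select} and the scales within $Ck$ of an endpoint of $\sigma$.
Put $N_{k_0}=\emptyset$.
Then $\#N_k\lesssim k$.
Propositions~\ref{prop:select} and~\ref{prop:structure}(2) show that $\size(fe^{i\phi}\one_{\Gamma_0},x,s)<\eps_k$ for $s\in\sigma\setminus N_k$.
The first sum on the right is therefore $O(\sum_kk\eps_k)=O(1)$.

Fix $j\ge1$, and put $I_s=T_s(f\omega_je^{i\psi_j})(x)$.
Let $s_k$ be the largest $s\in\sigma$ for which some $(\psi,D)\in\calR_k$ satisfies
\begin{equation}\label{eq:lock}
x\in D,\qquad2^s\le r_D,\qquad\|\psi-\psi_j\|_{2^s}\le1.
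\end{equation}
If there is no such $s$, or if $k=k_0$, put $s_k=\min\sigma-1$.
This sequence is nondecreasing.
If $s\in\sigma\setminus N_k$ and $\size(fe^{i\phi}\one_{\Gamma_j},x,s)\ge\eps_k$, then the same two propositions give $s_k\ge s-Ck$.
Together with \eqref{eq:profile}, this yields
\begin{equation}\label{eq:small}
|I_s|\lesssim\eps_k\quad\text{for }s\in\sigma\setminus N_k,\ s>s_k+Ck.
\end{equation}
For a large constant $C_1$ and $k>k_0$, put
\[
\sigma_k=\big(\Z\cap[s_{k-1}+C_1k,\ s_k-k]\big)\setminus N_{k-1}.
\]
These sets are disjoint, and each is a union of $O(k)$ intervals.
Only $O(l^2)$ scales $s\le s_l+Cl$ in $\sigma$ lie outside $\bigcup_k\sigma_k$.
By \eqref{eq:small}, the scales outside $\bigcup_k\sigma_k$ contribute $O(\sum_ll^2\eps_l)=O(1)$.
It remains to prove
\begin{equation}\label{eq:goal}
\Big|\sum_{s\in\sigma'}I_s\Big|\lesssim\eps_k^c\quad\text{for every interval }\sigma'\subseteq\sigma_k.
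\end{equation}

Suppose that $\sigma_k\ne\emptyset$.
Let $(\psi,D)\in\calR_k$ satisfy \eqref{eq:lock} with $s=s_k$, and put $F=fe^{i\psi}$.
For a constant $\zeta$ of modulus one,
\begin{equation}\label{eq:replace}
I_s=\zeta T_s(\omega_jF)(x)+O(2^{s-s_k}),
\end{equation}
and these errors sum to $O(\eps_k)$ over $\sigma_k$.

We claim that every $s\in\sigma_k$ is admissible at $x$ for $F$, $D$, and $\eps=\eps_{k-1}$.
Otherwise $\size(F,x,s')>\eps_{k-1}$ for some $s'\ge s$ with $2^{s'}\le20r_D$.
Then $k-1>k_0$.
Since $\psi$ is regular on $B(x,2^{s'+1})$, the scale $s'$ is not exceptional for $\psi$.
Proposition~\ref{prop:select} with $Z=\R^n$ and \eqref{eq:UC} supply $(\psi',D')\in\calR_{k-1}$ with $x\in D'$, and a radius $r$, such that
\[
\eps_k^C2^{s'}\le r\le r_{D'},\qquad\|\psi-\psi'\|_r\le\eps_k^{-C}.
\]
If $C_1$ is large, both $\psi-\psi'$ and $\psi-\psi_j$ have norm at most $1/2$ at the radius $2^{s_{k-1}+1}\le r$.
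This contradicts the maximality of $s_{k-1}$ and proves the claim.

\subsection{Use of the testing condition}
Let $K$ be homogeneous, and assume \eqref{eq:test} for all $p$.
For every $k$ and every $(\psi,D)\in\calR_k$, remove the exceptional set of Lemma~\ref{lem:rough} for $fe^{i\psi}$, $D$, and $\eps_{k-1}$.
Remove also the subset of $D$ on which $T(e^{-i\psi}\one_{2D})>\eps_k^{-1/2}$.
Both sets have measure $O_A(\eps_k^A|D|)$ for any prescribed $A$, so the total measure removed is $O(\|f\|_q^q)$.

We have
\begin{equation}\label{eq:mean}
T_s(\omega_jF)(x)=\kappa_s^{\omega_j}*F(x)+m(\omega_j)\int\frac{\chi(2^{-s}|x-y|)}{|x-y|^n}F(y)\,dy.
\end{equation}
For $s\in\sigma'$, the last integral is $O(\eps_k)$ by admissibility.
By \eqref{eq:small} at level $k-1$ and \eqref{eq:replace}, we also have $|\kappa_s^{\omega_j}*F(x)|\lesssim\eps_k$.
Lemma~\ref{lem:rough} therefore bounds the sum over $\sigma'$ of the first terms in \eqref{eq:mean} by $O(\eps_k^c)$.

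Since $K$ is homogeneous, $T_s\omega_j(x)=|S|(\log2)\,m(\omega_j)$ for every $s$.
By \eqref{eq:profile} and \eqref{eq:lock},
\[
|m(\omega_j)|\,\#\sigma'\lesssim1+\Big|\sum_{s\in\sigma'}T_s(e^{i(\phi-\psi)})(x)\Big|\lesssim1+T(e^{-i\psi}\one_{2D})(x)\lesssim\eps_k^{-1/2}.
\]
The second terms in \eqref{eq:mean} thus sum to $O(\eps_k^{1/2})$.
This proves \eqref{eq:goal}.

\subsection{Testing in $L^1$}
Suppose that $\Phi_x=\Phi$ and that \eqref{eq:test} holds with $p=1$.
Fix $\psi\in\Phi$.
Let $G_\rho^R$ be the function $T(e^{-i\psi})$ with both truncation radii restricted to $[\rho,R]$.
For $\rho\le R$ we have $G_\rho^R\le G_0^R\le G_\rho^R+G_0^\rho$.
On a ball of radius $\rho$, the oscillation of $G_\rho^R$ is $O(1)$ by the kernel estimates, and the mean of $G_0^\rho$ is $O(1)$ by \eqref{eq:test}.
Hence $G_0^R$ has BMO norm $O(1)$, and mean $O(1)$ on balls of radius at least $R$.
For $x\in B$,
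\[
T(e^{-i\psi}\one_B)(x)\lesssim G_0^{r_B}(x)+\log\frac{2r_B}{\dist(x,\partial B)}.
\]
The John--Nirenberg inequality gives \eqref{eq:test} for all $p<\infty$.
This finishes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:all}}

Clearly (1) implies (2), so assume (2).
We will show that the relevant profiles are almost constant.
Call $x$ \emph{$(\delta,L)$-bad} for $(\psi,R)$ if there are $\phi\in\Phi$, $b\in\R$, $0<r\le R/L$, and caps $U,V\subset S$ of radius $\delta^2$ such that, for $r\le t\le Lr$,
\[
|(\phi-\psi)(x+t\theta)-b|\le\delta\ \text{ if }\theta\in U,\qquad|(\phi-\psi)(x+t\theta)-b|\ge2\delta\ \text{ if }\theta\in V.
\]

\begin{lemma}\label{lem:bad}
There is $C_2$ such that, for small $\delta$, all $\psi\in\Phi$, and all $R>0$, no ball of radius $R$ consists of $(\delta,\delta^{-C_2})$-bad points for $(\psi,R)$.
\end{lemma}
\begin{proof}
Badness is a tame condition.
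By (T2), it suffices to show for fixed $\delta$ that a ball $B$ of $(\delta,L)$-bad points for $(\psi,r_B)$ can exist only for bounded $L$.

Choose a smooth $\beta:\R\to[0,1]$ that equals $1$ on $[-\delta,\delta]$ and vanishes outside $(-2\delta,2\delta)$.
Write $\beta(t)=\int e^{i\lambda t}\,d\nu(\lambda)$ with $\nu$ finite.
Let $Y_1,Y_2,\dots$ be a basis of the spherical harmonics of positive degree, and let $T^{Y_l}$ be the corresponding operators \eqref{eq:T}.
Since $\lambda\psi\in\Phi$, the function $\int T^{Y_l}(e^{-i\lambda\psi}\one_{2B})\,d|\nu|(\lambda)$ has mean at most $A_l$ on $B$, with $A_l$ independent of $\psi$ and $B$.
At some $x\in B$, it is at most $2^{l+1}A_l$ for all $l$ simultaneously.

Take $\phi,b,r,U,V$ for this $x$, and put
\[
w(\theta)=\frac1{\log L}\int_r^{Lr}\beta\big((\phi-\psi)(x+t\theta)-b\big)\,\frac{dt}t.
\]
Then $0\le w\le1$, with $w=1$ on $U$ and $w=0$ on $V$.
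Since $\lambda\phi\in\Phi$, we also have $|\int_SY_lw|\le2^{l+1}A_l/\log L$.
If $L$ could tend to infinity, a weak limit of these functions would be constant, but equal to $1$ on one cap and to $0$ on another.
\end{proof}

Let $K$ be a CZ kernel with uniformly $L^2$ bounded truncations, and follow Section~\ref{sec:reduce}.
Fix a large $A$.
For every $k$ and $(\psi,D)\in\calR_k$, remove the exceptional set of Lemma~\ref{lem:tree} for $fe^{i\psi}$, $D$, and $\eps_{k-1}$.
For every dyadic $\delta\le\eps_k^A$, remove also the points of $D$ that are $(\delta,\delta^{-C_2})$-bad for $(\psi,\delta r_D)$.
These have measure $O(\delta|D|)$ by Lemmas~\ref{lem:bad} and~\ref{lem:thick}.
The total measure removed is $O(\|f\|_q^q)$.

Fix $x,\phi,\sigma,j$ as before.
Let $l_0$ be the least $l>k_0$ such that $\size(fe^{i\phi}\one_{\Gamma_j},x,s)\ge\eps_l$ for some $s\in\sigma\setminus N_l$.
For $l<l_0$, we have $|I_s|\lesssim\eps_l$ outside $N_l$.
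If there is no such $l_0$, this gives $\sum_{s\in\sigma}|I_s|\lesssim1$.
Otherwise it shows that the lowest $C_1l_0$ scales of $\sigma$ contribute $O(1)$, and we omit them.
It thus suffices to prove \eqref{eq:goal} when
\[
J:=s_k-\min\sigma\ge\tfrac12C_1\max(k,l_0).
\]

By Propositions~\ref{prop:select} and~\ref{prop:structure}(2), the difference $\phi-\psi_j$ has oscillation at most $1$ on a ball $B(y,\eps_{l_0}^C|y-x|)\subset\Gamma_j$.
If the constant in the definition of $N_l$ is large enough, Lemma~\ref{lem:profile} shows that $h_j$ has bounded oscillation on a subset of $\Gamma_j$ of measure at least $\eps_{l_0}^C$.
Choose a dyadic $\delta\sim2^{-c_1J}$, where $c_1$ is small in terms of $C_2$ and the constants in Lemma~\ref{lem:profile}.
Then choose $C_1$ so large that $\delta\le\eps_k^A$ and $\delta^{1/2}\le\eps_{l_0}^C$.
By pigeonholing, there is $b_0$ such that $|h_j-b_0|\le\delta/2$ on a subset of $\Gamma_j$ of measure $\gtrsim\delta^{3/2}$.

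Consider the radii corresponding to the middle third of $[\min\sigma,s_k]$.
They are less than $\delta r_D$, and they include two intervals of ratio $\delta^{-C_2}$ separated by a factor of $2$.
On this range, the errors and the exceptional measure in Lemma~\ref{lem:profile} are $O(\delta^3)$.
By \eqref{eq:lock}, so is the oscillation of $\psi-\psi_j$.

Put $b=b_0+(\psi_j-\psi)(x)$.
By Lemma~\ref{lem:thick}, a cap $U$ as in the definition of badness exists for both intervals.
Since $x$ is not bad, no cap $V$ exists.
Hence, for each of the two intervals, the directions along which $|\phi-\psi-b|\ge2\delta$ throughout that interval have measure $O(\delta^2)$.
Apart from the exceptional directions, these two sets cover $\{\theta\in\Gamma_j:|h_j-b_0|\ge3\delta\}$.
They also cover $S\setminus\Gamma_j$, because there $\phi-\psi_j$ is monotone along the ray and $|E(\phi-\psi_j)|\ge1$.
It follows that $\|\omega_j-e^{ib_0}\|_{L^1(S)}\lesssim\delta$.

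By H\"older's inequality, replacing $\omega_j$ by $e^{ib_0}$ in \eqref{eq:replace} costs $O(J\delta^{1/q'})=O(\eps_k^c)$ in total.
Lemma~\ref{lem:tree} now gives \eqref{eq:goal}.
This proves Theorem~\ref{thm:all}.

\section{Proofs of the corollaries}

In verifying \eqref{eq:test} at $x\in B$, we may restrict the radii to $(0,\rho(x))$, where $\rho(x)\le\dist(x,\partial B)$ is chosen so that a bounded number of prescribed phases are regular on $B(x,10\rho(x))$.
The other radii contribute $O(\log(2r_B/\rho(x)))$.
By Lemma~\ref{lem:regular}, we can arrange that every power of this function has bounded mean on $B$.

\begin{proof}[Proof of Corollary~\ref{cor:space}]
Prescribe a basis of $\Phi$, and extend the other members to $\CC^n$ by linearity.
Let $g\in\Phi$ and $2^s\le\rho(x)$, and put $\lambda_s=\|g\|_{2^s}$.
If $\Omega$ has mean zero, then $|T_s(e^{ig})(x)|\lesssim\lambda_s$.
If $\lambda_s\ge1$, then \eqref{eq:UC} and Lemma~\ref{lem:thick} show that $\{2^s|\nabla g|\le\lambda_s^{1/2}\}$ has relative measure $O(\lambda_s^{-c})$ in $B(x,2^s)$.
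Lemma~\ref{lem:vdc} gives $|T_s(e^{ig})(x)|\lesssim\lambda_s^{-c}$.
Since $\lambda_{s+1}\ge2\lambda_s$, the sum over $s$ is bounded, and Theorem~\ref{thm:all} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
For necessity, take $Q(z)=\lambda H(z)/|z|^{2l}$, where $H$ is a real $G$-invariant homogeneous polynomial of degree $2l$.
Applying $T$ to the indicator of a ball gives $\int_S\Omega e^{i\lambda H}=0$ for all $\lambda$, so $\int_S\Omega H=0$.
Such $H$ are dense in the real continuous even $G$-invariant functions on $S$, and the stated condition follows.

For sufficiency, let $\Phi$ consist of all quotients of polynomials of degree at most $2d$, set to zero where the denominator vanishes.
Prescribe the test phase $\psi$, and take $x$ as the origin.
Then $g=\phi-\psi=Q+u$, where $u$ is rational and holomorphic on the complex ball of radius $10\rho(x)$.
Let $(a,b)\subset(0,\rho(x))$ be as in Lemma~\ref{lem:profile}, with profile $\omega=e^{ih}\one_\Gamma$.
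By \eqref{eq:profile},
\[
\int_{a<|y|<b}K(0,y)e^{ig(y)}\,dy=\log(b/a)\int_S\Omega\omega+O(1).
\]
Put $\eta=(a/b)^{1/4}$, which we may assume small.
By the hypothesis on $\Omega$, it suffices to show that $\omega$ is invariant under $G$ and under $\theta\mapsto-\theta$, up to $O(\eta^c)$ in $L^1(S)$.

Suppose that a rational function of bounded degree has modulus at most $\lambda$ on a subset of relative measure $\delta$ in a ball.
Then its modulus is at most $\delta^{-C}\lambda$ outside a subset of relative measure $\delta$.
This follows from Lemmas~\ref{lem:thick} and~\ref{lem:bern} for the numerator and the denominator.
Applying it to $Eg$ on $B(0,\sqrt{ab})$ shows that either $\Gamma$ or $S\setminus\Gamma$ has measure $O(\eta^c)$.
In the first case we are done.

In the second case, apply the same observation to $t\mapsto g(t\theta)-h(\theta)$ on $[-\sqrt{ab},\sqrt{ab}]$.
It gives $h(-\theta)=h(\theta)+O(\eta^c)$ outside a set of measure $O(\eta^c)$.
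For $\gamma\in G$, the function $v=u-u\circ\gamma$ is holomorphic, vanishes at the origin, and equals $g-g\circ\gamma$ off the zeros of the denominators.
Thus $|Ev|\lesssim\eta^c$ on at least half of $A_{\sqrt{ab}}$, and \eqref{eq:UC} gives $|v|\lesssim\eta^c$ on this annulus.
By Lemma~\ref{lem:profile}, $h\circ\gamma=h+O(\eta^c)$ outside a set of measure $O(\eta^c)$.
Theorem~\ref{thm:main} now applies.
\end{proof}

\appendix
\section{An oscillatory integral estimate}

\begin{lemma}\label{lem:vdc}
Let $g:\R^n\to\R$ and $Z\subseteq\R^n$ range over tame families.
If $w$ is a bump on $B$ and $N\ge1$, then
\[
\Big|\int_Ze^{ig}w\Big|\lesssim|\{y\in Z\cap B:r_B|\nabla g(y)|\le N\}|+N^{-\tau/2}|B|.
\]
\end{lemma}
\begin{proof}
Rescale so that $r_B=1$.
Up to a uniform error $O(N^{-\tau/2})$, we may replace $w$ by a bounded smooth function with gradient $O(N^{1/2})$.
Split $\{y\in Z\cap B:|\nabla g|>N\}$ into $n$ tame sets, on the $j$th of which $|\partial_jg|\ge N/\sqrt n$.
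Apart from $O(1)$ points, each line parallel to $e_j$ meets the $j$th set in $O(1)$ intervals on which $\partial_jg$ is continuous and monotone.
Integration by parts bounds the integral over each interval by $O(N^{-1/2})$.
\end{proof}

\section{Two counterexamples}\label{sec:counter}

Both examples are on the line.

\subsection{General kernels}
Choose a smooth $v$ supported in $\{1/4<|t|<1\}$ whose integrals against $1$, $\operatorname{sgn}t$, and $e^{it}$ vanish, and with $\int v(t)e^{it}\operatorname{sgn}t\,dt=1$.
Put
\[
K(x,y)=\sum_{s\in\Z}e^{i2^{-s}x}v_s(x-y),\qquad\Phi_x=\Phi=\{\pi\one_{(a,\infty)}:a\in\R\}.
\]
Each summand has integral zero in both variables, so the truncations of $K$ are uniformly bounded on $L^2$ by the Cotlar--Stein lemma.
At scales below the distance from $x$ to the jump of $\psi$, all but $O(1)$ summands annihilate $e^{i(\phi-\psi)}$.
Hence \eqref{eq:test} holds for all $p$.

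The choice $a=x$ multiplies $K$ by $\operatorname{sgn}(x-y)$.
The transpose of the resulting sum over $-N\le s\le0$ maps $\one_{[-2,2]}$ to a function that equals $\sum_{s=-N}^0e^{i2^{-s}y}$ on $[-1,1]$.
Its $L^2$ norm is $\gtrsim N^{1/2}$, so $T$ is unbounded.

\subsection{Logarithmic phases}
Let $K(x,y)=1/(y-x)$ and $\Phi=\{\lambda\log|\cdot-a|:\lambda,a\in\R\}$, and let $\Phi_x$ consist of the phases with $a=x$.
Take $\psi=\lambda'\log|\cdot-a|$ and $2^s\le|x-a|/2$, and put $\mu_s=|\lambda'|2^s/|x-a|$.
For $\phi\in\Phi_x$ we have
\[
|T_s(e^{i(\phi-\psi)})(x)|\lesssim\min(\mu_s,\mu_s^{-1/2}).
\]
The first bound holds because $\phi$ is even about $x$.
The second is the second derivative test in the variable $\log|y-x|$.
Hence \eqref{eq:test} holds for all $p$.

Unboundedness follows by an argument similar to that in \cite{CGHS}.
On $\xi>0$, the multiplier for the phase $\lambda\log|y-x|$ is $m(\lambda)\xi^{-i\lambda}$, where $|m(\lambda)|\sim1$ for $0\le\lambda\le1$.
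Put $f(y)=w(y)\sum_{j=1}^Ne^{i\xi_jy}$, where $\xi_j=\exp(10^j)$ and $w$ is a Schwartz function with spectrum in $[-1,1]$ and $w\ge1$ on $[0,1]$.
For each $x\in[0,1]$, nested intervals give $\lambda\in[0,1]$ such that $\xi_jx-10^j\lambda$ is within $\pi/3$ of $2\pi\Z$ for all $j$.
Thus $Tf\gtrsim N$ on $[0,1]$ for large $N$, while $\|f\|_2\sim N^{1/2}$.

\end{document}
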